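\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\renewcommand{\theparagraph}{\arabic{paragraph}}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\newenvironment{thm}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\FP}{\mathbb{F}\mathrm{P}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Un}{\mathrm{S}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Clifford tubes maximize focal radii}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a closed two-sided hypersurface immersed in a complete manifold with sectional curvature at least $1$, and assume that its two focal radii add up to at least $\tfrac\pi2$.
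We prove that it is diffeomorphic to the standard sphere unless, up to coverings, it is a Clifford hypersurface in the unit sphere or its analog in a complex or quaternionic projective space.
This settles a conjecture of Gromov: the projective examples are its only exceptions.
\end{abstract}

\paragraph{Introduction.}
Throughout the note, $M$ is a complete connected Riemannian manifold of dimension $n+1\geqslant3$ with sectional curvature at least $1$,
and $\Sigma$ is a closed connected $n$-manifold immersed in $M$ with a unit normal field.
The metric and the immersion are $C^\infty$-smooth.

Let us move $\Sigma$ along its normal geodesics.
It remains immersed until some time $r_+$ in one direction, and until some time $r_-$ in the other;
these are the \emph{focal radii} of $\Sigma$.
\textit{How large can $r_++r_-$ be if $\Sigma$ is not a sphere?}
(Passing to a parallel hypersurface, one can always arrange that $r_+=r_-$.)

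For the Clifford product $\Sph^k(\cos\tau)\times\Sph^{n-k}(\sin\tau)$ in the unit sphere, we have $r_++r_-=\tfrac\pi2$.
Michael Gromov conjectured that this is the only extremal case:
\textit{if $M$ is simply connected, $\Sigma$ is not a sphere, and $r_++r_-\geqslant\tfrac\pi2$, then $M$ is the unit sphere, and $\Sigma$ is a Clifford product}
\cite[10.D]{gromov}; see also \cite[§~1]{duan-tian}.

Several cases have been worked out.
Jintian Zhu treated tori in three-dimensional spheres with curvature at least $1$ \cite{zhu}.
If $M$ is the unit sphere, then the inequality $r_++r_-\leqslant\tfrac\pi2$ follows from a theorem of Pedro Z\"uhlke \cite{zuhlke}, and the equality case is due to Liangqi Duan and Renwen Tian \cite[Theorem C]{duan-tian};
an embedded version was proved earlier by Jian Ge \cite{ge}.

For general $M$, Tsz-Kiu Aaron Chow and Jingbo Wan proved the inequality and its rigidity assuming that $b_1(\Sigma)\ne0$ \cite{chow-wan}.
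They use the Bochner formula, which also covers other Betti numbers, but under additional conditions on the curvature of $M$.
In the same paper they describe the equality case in $\CP^m$ and $\HP^m$.
Most of the hypersurfaces that appear there are not spheres (see §~\ref{tubes}), so they have to be added to Gromov's list.

\textit{Is the list complete now?}

We prove that it is, with no extra assumptions on the topology of $\Sigma$ or on the curvature of $M$.
The case $r_++r_->\tfrac\pi2$ reduces quickly to a theorem about convex hypersurfaces (see §~\ref{sphere}).
The main result is the classification in the case of equality (see §~\ref{rigidity}).

\paragraph{Sphere theorem.}\label{sphere}
\textit{If $r_++r_->\tfrac\pi2$, then $\Sigma$ is diffeomorphic to the standard sphere $\Sph^n$.}

\medskip

We rely on the following result of Jost-Hinrich Eschenburg \cite[Theorem A]{eschenburg}, which goes back to an idea of Gromov.

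\begin{thm}{Eschenburg's theorem}
Suppose that a closed connected $n$-manifold, $n\geqslant2$, is immersed as a hypersurface with definite second fundamental form in a complete manifold of nonnegative sectional curvature.
Then it is diffeomorphic to $\Sph^n$.
\end{thm}

Denote by $\gamma_x$ the unit-speed normal geodesic at $x\in\Sigma$, and set $f_t(x)=\gamma_x(t)$.
We are free to shift the parameter $t$ by a constant.
Each vector $w\in\T_x\Sigma$ gives a normal Jacobi field $J_w(t)=df_t(w)$ along $\gamma_x$.
If $f_t$ is an immersion, then its shape operator $A=A_t$ is defined by $AJ_w=J_w'$.

\begin{thm}{Riccati lemma}
Suppose that $f_t$ is an immersion for $a<t<\tfrac\pi2$.
Let $E$ be a parallel unit normal field along $\gamma_x$.
Then on this interval the function
\[\theta(t)=t+\arctan\langle A_tE,E\rangle\]
is nonincreasing, and $0\leqslant\theta\leqslant a+\tfrac\pi2$.
If $\theta$ is constant, then $E$ is an eigenvector of $A_t$, and the sectional curvature $\sec(E,\gamma_x')$ equals $1$.
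\end{thm}

\begin{proof}
By the Riccati equation, the function $s=\langle AE,E\rangle$ satisfies
\[s'=-|AE|^2-\sec(E,\gamma_x')\leqslant-s^2-1.\]
This gives the monotonicity and its equality case.
The bounds follow since $|\theta(t)-t|<\tfrac\pi2$ near both ends of the interval.
\end{proof}

\begin{proof}[Proof of the sphere theorem]
Shift the parameter so that the lemma applies with some $a\in(-\tfrac\pi2,0)$.
Then $A_t\geqslant-\tan t>0$ for $a<t<0$.
Apply Eschenburg's theorem to $f_t$.
\end{proof}

\paragraph{Clifford tubes.}\label{tubes}
Let $\mathbb F$ stand for $\mathbb C$ or $\mathbb H$.
We normalize the canonical metric on $\FP^m$ so that its sectional curvatures fill the interval $[1,4]$.
By a \emph{Clifford tube} we mean the set of points at a fixed distance $\tau\in(0,\tfrac\pi2)$ from
\begin{itemize}
\item a great sphere $\Sph^k$ in the unit sphere $\Sph^{n+1}$, where $1\leqslant k\leqslant n-1$, or
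\item a projective subspace $\FP^k$ in $\FP^m$, where $1\leqslant k\leqslant m-2$.
\end{itemize}

As $\tau$ runs from $0$ to $\tfrac\pi2$, the tube remains smooth, and then collapses to the dual subspace $\Sph^{n-k}$ or $\FP^{m-1-k}$.
So $r_++r_-=\tfrac\pi2$ for each Clifford tube.

The tubes of the first kind are the Clifford products.
A tube of the second kind is the sphere bundle of a vector bundle over $\FP^k$ of real rank at least $2d$, where $d=\dim_\RR\mathbb F$.
By the Gysin sequence, it has nontrivial cohomology in degree $d<n$.
Thus \textit{no Clifford tube is a sphere}.
The tube around $\CP^1\subset\CP^3$ is the smallest counterexample to the original form of the conjecture.

To recognize the ambient space, we will use a theorem of Luis Guijarro and Frederick Wilhelm \cite{guijarro-wilhelm}.

\begin{thm}{Guijarro--Wilhelm theorem}
Suppose that $M$ is simply connected and contains a closed embedded submanifold of positive dimension and codimension that has no focal points at distances less than $\tfrac\pi2$.
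Then $M$ is a sphere or a projective space with a standard metric.
\end{thm}

\paragraph{Rigidity theorem.}\label{rigidity}
\textit{Suppose that $r_++r_-\geqslant\tfrac\pi2$ and $\Sigma$ is not diffeomorphic to $\Sph^n$.
Then the universal cover of $M$ is isometric to the unit sphere, to $\CP^m$, or to $\HP^m$, and every connected lift of $\Sigma$ is a finite covering of a Clifford tube.}

\medskip

The proof takes §§~\ref{rigidity}--\ref{end}.
From now on, the parameter is chosen so that $f_t$ is an immersion for $0<t<\tfrac\pi2$, and the given immersion is one of these.
Set
\[f=f_0,\qquad \nu(x)=\gamma_x'(0),\qquad \bar f=f_{\pi/2},\qquad\bar\nu(x)=-\gamma_x'(\tfrac\pi2).\]
The map $f$ might be singular, and its rank might vary.
On the other hand, $\nu$ is an immersion of $\Sigma$ into the unit tangent bundle $\Un M$, since the geodesic flow takes it to the normal field of $f_{\pi/4}$.
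We call $\nu$ the \emph{front}, and $\bar\nu$ the \emph{opposite front}.
Reversing time swaps them, so every statement about one front holds for the other.

Consider the bilinear form on $\Sigma$ defined by
\[B(v,w)=\langle\nabla_v\nu,df(w)\rangle=\langle J_v'(0),J_w(0)\rangle.\]

\begin{thm}{Front lemma}
Let $w\in\T_x\Sigma$.
\begin{enumerate}
\item The form $B$ is symmetric and nonnegative.
\item If $d\bar f(w)=0$, then $|df(w)|\leqslant|\nabla_w\bar\nu|$.
\item If $\nabla_w\nu=0$ and $|df(w)|=1$, then $d\bar f(w)=0$, $|\nabla_w\bar\nu|=1$, and $\sec(df(w),\nu(x))=1$.
\end{enumerate}
\end{thm}

\begin{proof}
By the Riccati lemma,
\begin{equation}\label{eq:A}
-\tan t\leqslant A_t\leqslant\cot t\qquad\text{for}\quad 0<t<\tfrac\pi2.
\end{equation}
Since $B(v,w)$ is the limit of $\langle A_tJ_v,J_w\rangle$ as $t\to0$, we get (a).
By \eqref{eq:A}, the ratio $|J_w(t)|/\cos t$ is nondecreasing; comparing its limits at $0$ and $\tfrac\pi2$, we get (b).

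For (c), let $J=J_w$, and let $E$ be the parallel field with $E(0)=J(0)$.
Then $J'=O(t)$ and $E-J=O(t^2)$.
By \eqref{eq:A},
\[\langle AE,E\rangle=\langle J',J\rangle+2\langle J',E-J\rangle+\langle A(E-J),E-J\rangle=O(t).\]
So $\theta(t)\to0$ as $t\to0$, and therefore $\theta\equiv0$.
Hence $\sec(E,\gamma_x')=1$ and $AE=-\tan t\cdot E$.
The field $Y=\cos t\cdot E$ solves $Y'=AY$, so it is a Jacobi field.
It has the same initial data as $J$; thus $J=\cos t\cdot E$, and (c) follows.
\end{proof}

Part (a) says that both fronts are infinitesimally convex.
The proof splits into two cases, depending on whether $\nu$ can turn by angle $\pi$ while $f$ stays at one point.
If it cannot, then $\Sigma$ is a sphere (§~\ref{without}).
If it can, then the two fronts make each other rigid (§~\ref{with}).
This alternative resembles Richard Sacksteder's theorem on Euclidean hypersurfaces \cite{sacksteder}, and the two fronts play the role of the dual sets of Detlef Gromoll and Karsten Grove \cite{gromoll-grove}.

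\paragraph{Convex charts.}\label{charts}
Denote by $\Un_p$ the unit sphere in $\T_pM$.
A compact set $G\subset\Sigma$ will be called \emph{small} if $f$ maps it to a single point $p$, and $\nu$ maps it injectively onto a convex subset of an open hemisphere in $\Un_p$.

Once a chart is fixed, every unit vector $\eta$ at a point $q$ defines a closed half-space $\Pi_\eta$ of the coordinate space: its boundary is tangent to $\eta^\perp$ at $q$, and $\eta$ points outside.
We say that $\eta$ is a \emph{normal} of a convex set $K$ if $q\in K\subset\Pi_\eta$.

\begin{thm}{Chart lemma}
Let $G$ be a small set over $p$.
Then there is a chart $(u,h)\in\RR^n\times\RR$ centered at $p$ such that the following holds for every sufficiently small open neighborhood $U$ of $G$.
The restriction $\nu|_U$ is an embedding, $\langle\nu,\partial_h\rangle>0$ on $U$, the convex set
\[K=\bigcap_{y\in U}\Pi_{\nu(y)}\]
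is the subgraph of a Lipschitz function, and
\begin{enumerate}
\item $f(U)\subset K$; that is, all vectors in $\nu(U)$ are normals of $K$;
\item if a unit vector $\eta$ at a point of $K$ is sufficiently close to $\nu(G)$ and $f(U)\subset\Pi_\eta$, then $\eta\in\nu(U)$;
\item for all small $\varepsilon>0$ and all $y\in U$, the closed Riemannian $\varepsilon$-ball centered at $f_\varepsilon(y)$ meets $K$ only at $f(y)$.
\end{enumerate}
Moreover, given a smooth hypersurface $P\ni p$ orthogonal to a vector in $\nu(G)$, the chart can be chosen so that near $p$ the hypersurface $P$ is the graph of a concave function.
\end{thm}

The proof uses George Minty's parametrization of monotone relations \cite{minty}.

\begin{proof}
Start with any chart centered at $p$ such that $\langle\nu,\partial_h\rangle>0$ on $G$.
A unit vector near $\nu(G)$ is dual to a positive multiple of a covector $dh+\xi\cdot du$, where $\xi\in\RR^n$.
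So $(u,h,\xi)$ are coordinates on $\Un M$; we also regard them as functions on $\Sigma$ near $G$.
Since $\nu\perp df$, we have
\[dh=-\xi\cdot du\qquad\text{on }\Sigma.\]
Up to a positive factor, $B$ equals $d\xi\cdot du$ plus a Christoffel term that is quadratic in $df$.
Therefore $d\xi\cdot du\geqslant-C|du|^2$ near $G$ for all large $C$.
Replacing $h$ by $h-\tfrac C2|u|^2$ changes $\xi$ to $\xi+Cu$.
So we can assume that
\[d\xi\cdot du\geqslant0;\]
for large $C$, the statement about $P$ holds as well.

It follows that $\mu=u+\xi$ is a local diffeomorphism near $G$.
Indeed, if $d\mu(w)=0$, then $du$, $d\xi$, and $dh$ vanish on $w$, and so $w=0$.
On $G$ we have $\mu=\xi$; hence $\mu|_G$ is injective and has convex image.
Thus $\mu$ maps a neighborhood of $G$ diffeomorphically onto a convex open set $\Omega\subset\RR^n$.
In particular, $\nu$ is an embedding there.
Consider
\[a=\tfrac12|u|^2+\xi\cdot u+h\qquad\text{and}\qquad b=\tfrac12|\xi|^2-h\]
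as functions of $\mu\in\Omega$.
We have $a+b=\tfrac12|\mu|^2$, $da=u\cdot d\mu$, and $db=\xi\cdot d\mu$.
Both functions are convex since $du\cdot d\mu\geqslant0$ and $d\xi\cdot d\mu\geqslant0$.

If $U$ is small, then $\mu_*=u_z+\xi_y$ lies in $\Omega$ for all $y,z\in U$; the subscripts denote values at points.
By convexity,
\begin{align*}
\tfrac12|\mu_*|^2=a(\mu_*)+b(\mu_*)
&\geqslant a(\mu_z)+u_z\cdot(\xi_y-\xi_z)+b(\mu_y)+\xi_y\cdot(u_z-u_y)\\
&=\tfrac12|\mu_*|^2+h_z-h_y+\xi_y\cdot(u_z-u_y).
\end{align*}
This means that $f(z)\in\Pi_{\nu(y)}$, which proves (a).
Since $\xi$ is bounded on $U$, the set $K$ is the subgraph of a Lipschitz function.

Let $\eta=(u,h,\xi)$ be as in (b).
Since $\eta$ is close to $\nu(G)$, there is $z\in U$ such that $u+\xi=u_z+\xi_z$.
By assumption,
\[h-h_z+\xi_z\cdot(u-u_z)\leqslant0\qquad\text{and}\qquad h_z-h+\xi\cdot(u_z-u)\leqslant0.\]
The sum of these inequalities is $|u-u_z|^2\leqslant0$.
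Hence $u=u_z$, $\xi=\xi_z$, and $h=h_z$; that is, $\eta=\nu(z)$.

Finally, small Riemannian balls near $p$ are strictly convex in the chart.
So the ball in (c) meets $\Pi_{\nu(y)}$ only at $f(y)$.
\end{proof}

A connected component of $f^{-1}(p)$ will be called a \emph{fiber}.
Apply the lemma to $G=\{x\}$, where $f(x)=p$.
It shows that $\nu$ identifies a neighborhood of $x$ in $f^{-1}(p)$ with a neighborhood of $\nu(x)$ in the convex set of normals of $K$ at $p$.
So each fiber is compact and open in $f^{-1}(p)$.
Let us equip it with the length metric pulled back from $\Un_p$.
Then it is locally isometric to convex subsets of the sphere.
In particular, \textit{$\nu$ maps locally shortest paths in a fiber to arcs of great circles}.

A curve $c\colon[0,\pi]\to\Sigma$ will be called a \emph{half-circle} if $f\circ c$ is constant and $\nu\circ c$ is a unit-speed arc of a great circle.
Since $\nu$ is an immersion, half-circles are smooth and uniformly Lipschitz; so they form a compact family.

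Note that \textit{a fiber without half-circles is small}.
Indeed, any two of its points are joined by a shortest path of length less than $\pi$.
So $\nu$ maps the fiber injectively onto a closed convex set without antipodal pairs, and such a set lies in an open hemisphere.

\paragraph{Fronts without half-circles.}\label{without}
\textit{If $\Sigma$ contains no half-circles, then it is diffeomorphic to $\Sph^n$.}

\begin{proof}
We will collapse the fibers, get a locally convex topological hypersurface, and then push it inward and smooth it.

\smallskip\noindent\textit{The space of fibers.}
Apply the chart lemma to a fiber $F$ over $p$, choosing $U$ so that $U\cap f^{-1}(p)=F$.
By (a) and (b), the set $\nu(F)$ is open and closed in the connected set of normals of $K$ at $p$; so these two sets coincide.
Hence every normal of $K$ at a point near $p$ is close to $\nu(F)$, and by (b) it belongs to $\nu(U)$.
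That is, over a neighborhood of $p$, the map $\nu$ identifies $U$ with the set of \emph{all} normals of $K$.

The normals at one point $q$ correspond to a compact connected set that is open in $f^{-1}(q)$; so they form a fiber.
Consequently, the quotient space $X$ of fibers is locally identified with $\partial K$.
It is Hausdorff, since distinct fibers over $p$ have disjoint neighborhoods $U$.
Thus $X$ is a closed topological manifold, and $f$ induces a locally injective map $\varphi\colon X\to M$.

There is an open Riemannian manifold $W\supset X$ with a local isometry $W\to M$ that extends $\varphi$.
To construct it, metrize $X$ and choose $\delta_0>0$ so that $\varphi$ separates distinct points at distance at most $2\delta_0$.
Then choose $\rho>0$ so that the $\rho$-balls centered at $\varphi(a)$ and $\varphi(b)$ are disjoint if $\delta_0\leqslant\dist(a,b)\leqslant2\delta_0$.
Take a copy of the open $\rho$-ball for each $a\in X$, and glue the copies for $a$ and $b$ along their overlap whenever $\dist(a,b)<\delta_0$.

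\smallskip\noindent\textit{The outer side.}
Near each of its points, $X\subset W$ coincides with the boundary of a set $K$ as above.
A nearby point outside $K$ lies on a geodesic that leaves $K$ in a normal direction, and by (c) this geodesic is unique.
By compactness, there is $\varepsilon>0$ such that $(x,t)\mapsto f_t(x)$ lifts to a diffeomorphism from $\Sigma\times(0,\varepsilon)$ onto an open set $W^+\subset W$, and $t=\dist_X$ on $W^+$.
Let $W^-$ be the complement of $W^+$ in the $\varepsilon$-neighborhood of $X$.
Near each point of $X$, the set $W^-$ coincides with $K$.

By \eqref{eq:A}, the function $\psi=\sin t$ satisfies $\psi''+\psi\geqslant0$ along unit-speed geodesics in $W^+$.
A positive function with this property cannot tend to zero at both ends of an interval shorter than $\pi$.
Therefore a short geodesic near $X$ with ends in $W^-$ cannot enter $W^+$.
In other words, $W^-$ is locally convex in the Riemannian sense.

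\smallskip\noindent\textit{The inner side.}
Denote by $r$ the distance to $X$ in $W^-$.
Let us repeat an argument of Jeff Cheeger and Detlef Gromoll \cite[Theorem 1.10]{cheeger-gromoll}.
Suppose that $r(q)>0$ is small, and a shortest path from $q$ to $X$ arrives at a point $a$ with velocity $\eta$.
Since $W^-$ contains the $r(q)$-ball centered at $q$, its tangent cone at $a$ is a half-space, and $\eta$ is its normal.
By local convexity, the hypersurface $Q=\exp_a(\eta^\perp)$ avoids the interior of $W^-$ near $a$.
So $r\leqslant\dist_Q$ near $q$, with equality at $q$.
The second fundamental form of $Q$ vanishes at $a$, and the Riccati comparison gives $\Hess(\sin\dist_Q)\leqslant-\sin r$ at $q$.
Hence, for small $r>0$,
\[(\sin r)''\leqslant-\sin r\]
along unit-speed geodesics in the barrier sense.

So $\sin r$ is strictly concave.
By the theorem of Robert Greene and Hung-Hsi Wu \cite{greene-wu}, a strictly concave function can be uniformly approximated on any compact set by smooth functions with negative definite Hessian.
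Fix a small $\delta>0$, and let $g$ be such an approximation of $\sin r$ on $\{\delta\leqslant r\leqslant5\delta\}$.

Patching the fields $\partial_h$ by a partition of unity, we get a smooth vector field $e$ near $X$ such that $\langle e,\nu\rangle>0$ on $\Sigma$.
It crosses $X$ from the interior of $W^-$ to $W^+$.
On both sides, shortest paths to $X$ meet it along normals of $K$.
By the first variation formula, near $X$ the function $t$ increases and $r$ decreases at a definite rate along any curve whose velocity is close to $e$.

Fix $\lambda>0$ much smaller than $\delta$.
If $g$ is sufficiently close to $\sin r$, then, by concavity,
\[\lambda\cdot d_qg(e)\leqslant g(q)-g(\exp_q(-\lambda e))<0\qquad\text{if}\quad 2\delta\leqslant r(q)\leqslant4\delta.\]
So $L=\{g=\sin3\delta\}$ is a closed smooth hypersurface with definite second fundamental form.
Each trajectory of $e$ in the $4\delta$-neighborhood of $X$ crosses both $L$ and $\{t=\delta\}$ exactly once and transversely.
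Hence $L$ is diffeomorphic to $\Sigma$.
It remains to apply Eschenburg's theorem to the immersion $L\to M$.
\end{proof}

\paragraph{Moving a half-circle.}\label{moving}
Given $y\in\Sigma$, denote by $P_y$ a small piece of the hypersurface $\exp_{f(y)}(\nu(y)^\perp)$ around $f(y)$.
Its second fundamental form vanishes at $f(y)$.
The side of $P_y$ to which $\nu(y)$ points will be called \emph{upper}.

\begin{thm}{Support lemma}
Let $G$ be a small set and $y\in G$.
If $z\in\Sigma$ is sufficiently close to $G$, then $f(z)$ does not lie on the open upper side of $P_y$.
\end{thm}

\begin{proof}
Apply the chart lemma to $G$, and also to the set $\{y\}$ for the opposite front.
We get neighborhoods $U\supset G$ and $\bar U\ni y$; fix a small $\varepsilon>0$ that meets (c) for both.

Suppose that a curve from $f(z)$ to $\bar f(y)$, where $z\in U$, is uniformly close to $\gamma_y|_{[0,\pi/2]}$.
Let us show that \textit{its length is at least $\tfrac\pi2$}.
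The map $(x,t)\mapsto f_t(x)$ is a local diffeomorphism on $\Sigma\times(0,\tfrac\pi2)$, and $t$ is $1$-Lipschitz in the pulled-back metric.
The middle part of the curve lifts to a curve near $\{y\}\times[\tfrac\varepsilon2,\tfrac\pi2-\tfrac\varepsilon2]$.
So our curve passes through $f_\varepsilon(y')$ and then through $f_{\pi/2-\varepsilon}(y'')$ for some $y'\in U$ and $y''\in\bar U$, and the length between these points is at least $\tfrac\pi2-2\varepsilon$.
By (a) and (c), each of the two remaining parts has length at least $\varepsilon$.

Now assume that $f(z)$ lies on the open upper side of $P_y$.
In Fermi coordinates along $\gamma_y$, we have $f(z)=\exp_{\gamma_y(t_0)}(\omega_0E(t_0))$, where $E$ is a parallel unit normal field, and the numbers $t_0>0$ and $\omega_0\geqslant0$ are small.
Consider the curve
\[t\mapsto\exp_{\gamma_y(t)}(\omega(t)E(t)),\qquad\text{where}\quad\tan\omega(t)=\frac{\tan\omega_0}{\cos t_0}\cos t\quad\text{and}\quad t_0\leqslant t\leqslant\tfrac\pi2.\]
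By the second Rauch comparison theorem \cite[Chapter 1]{cheeger-ebin}, its speed is at most $\sqrt{(\omega')^2+\cos^2\omega}$.
The latter is the speed of the curve $(\cos\omega\cos t,\cos\omega\sin t,\sin\omega)$ in $\Sph^2$.
This curve runs along a meridian to the pole $(0,1,0)$, starting in the open hemisphere centered at this pole.
So its length is less than $\tfrac\pi2$.

The constructed curve in $M$ joins $f(z)$ to $\bar f(y)$, and it approaches $\gamma_y$ as $z$ approaches $G$ --- a contradiction.
\end{proof}

\begin{thm}{Moving lemma}
Let $c$ be a half-circle and $0<s<\pi$.
Denote by $\eta$ the upper unit normal field of $P=P_{c(0)}$.
If $z\in\Sigma$ is sufficiently close to $c(s)$, then $f(z)\in P$, and $z$ is an interior point of a half-circle $c_z$ such that $\nu(c_z(0))=\eta(f(z))$.
Moreover, $c_z\to c$ as $z\to c(s)$.
\end{thm}

\begin{proof}
The arcs $c([0,s])$ and $c([s,\pi])$ are small sets.
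The hypersurfaces $P_{c(0)}$ and $P_{c(\pi)}$ coincide, but they have opposite upper sides.
Applying the support lemma to both arcs, we get $f(z)\in P$.

Apply the chart lemma to $G=c([0,s])$ and $P$.
By the support lemma, we can assume that $f(U)$ lies on the closed lower side of $P$, which is convex in the chart.
Therefore $f(U)\subset\Pi_\zeta$ for $\zeta=\eta(f(z))$.
By (a), the same holds for $\zeta=\nu(z)$, and hence for every $\zeta$ on the shortest arc between these two vectors in $\Un_{f(z)}$.
This arc is close to $\nu(G)$.
By (b), it lifts to an arc in $U$ that ends at $z$ and is close to $c|_{[0,s]}$.

In the same way, the arc from $\nu(z)$ to $-\eta(f(z))$ lifts to an arc that starts at $z$ and is close to $c|_{[s,\pi]}$.
Together they form $c_z$.
\end{proof}

\paragraph{Fronts with half-circles.}\label{with}
\textit{Suppose that $\Sigma$ contains a half-circle and is not diffeomorphic to $\Sph^n$.
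Then near every point of $\Sigma$, each of the fronts $\nu$ and $\bar\nu$ is a local diffeomorphism to the unit normal bundle of a totally geodesic submanifold of dimension between $1$ and $n-1$.}

\medskip

We will show that half-circles fill an open and closed set.
An argument of this type, for Euclidean semicircles on a submanifold of codimension two, appears in \cite[Proposition 3.2]{duan-tian}.

\begin{proof}
Let $Z\subset\Sigma$ be the union of all half-circles, and let $Z^\circ$ be the union of their interiors $c((0,\pi))$.
The set $Z$ is compact, and $Z^\circ$ is dense in it.
By the moving lemma, $Z^\circ$ is open in $\Sigma$.
Define $\bar Z$ and $\bar Z^\circ$ in the same way for the opposite front.

\smallskip\noindent\textit{Step 1: the form $B$ vanishes on $Z$.}
Let $x$ be an interior point of a half-circle $c$ over $p$.
Assume that $f$ has constant rank near $x$; such points are dense in $Z$.
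The rank is less than $n$, since $f\circ c$ is constant.
A neighborhood $O$ of $x$ is mapped by $f$ submersively onto a submanifold $N$.
Hence $\nu$ maps $O$ locally diffeomorphically to the unit normal bundle $\Un^\perp N$, which has dimension $n$.

Suppose that $z$ is close to $c(s)$, where $0<s<\pi$.
Then the half-circle $c_z$ has an arc in $O$.
So the whole great circle that contains $\nu\circ c_z$ is normal to $N$; in particular, $\nu(z)\in\Un^\perp N$.
Therefore $d\nu$ maps $\T_{c(s)}\Sigma$ onto the tangent space of $\Un^\perp N$.
By continuity, this holds for $s=0$ and $s=\pi$ as well.
It follows that, at all points of $c$,
\begin{equation}\label{eq:N}
df(\T\Sigma)=\T_pN\qquad\text{and}\qquad B(w,w)=-\langle\mathrm{II}(df(w),df(w)),\nu\rangle,
\end{equation}
where $\mathrm{II}$ is the second fundamental form of $N$.

Extend a given vector $w\in\T_x\Sigma$ to a smooth field $w(s)$ along $c$ with constant $df(w(s))$.
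By \eqref{eq:N},
\[B(w(s),w(s))=\alpha\cos s+\beta\sin s\]
for some constants $\alpha$ and $\beta$.
Since $B\geqslant0$ at both ends of $c$, we have $\alpha=0$.
Now extend $w$ smoothly to a neighborhood of $c(0)$ in $\Sigma$.
The function $B(w,w)$ is nonnegative and vanishes at $c(0)$.
So its differential vanishes there, and $\beta=0$.
Thus $B=0$ at $x$, and by density $B=0$ on $Z$.

\smallskip

At a point of $Z$, the images of $df$ and $\nabla\nu$ are now orthogonal subspaces of the $n$-dimensional space $\nu^\perp$.
The kernels of these maps intersect trivially, so
\begin{equation}\label{eq:split}
\T_y\Sigma=\ker df\oplus\ker\nabla\nu\qquad\text{for all}\quad y\in Z.
\end{equation}
The dimensions of both summands are upper semicontinuous; hence they are locally constant on $Z$.
In particular, the rank of $f$ is locally constant on the open set $Z^\circ$.
So the construction in Step 1 applies to every half-circle.
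The submanifolds $N$ are totally geodesic, since at each point $\mathrm{II}$ is orthogonal to an open set of unit normal vectors.

\smallskip\noindent\textit{Step 2: the rank of $f$ is positive on $Z$.}
Assume that it vanishes on a half-circle $c$ over $p$.
Consider the meridians of $\Un_p$ that start at $\nu(c(0))$ and lift to half-circles starting at $c(0)$.
They form a closed set.
Along each such lift the rank vanishes, so $\nu$ is a local diffeomorphism to $\Un_p$ near its midpoint.
By the moving lemma, nearby meridians lift to nearby half-circles, and these start at $c(0)$ since $\nu$ is locally injective.
So our set is open as well.
Since $n\geqslant2$, it contains all meridians.

The lifts are unique, so they depend continuously on the meridian.
Their endpoints lie in a finite set and therefore coincide.
We get a continuous injective map $\Un_p\to\Sigma$ that is a right inverse of $\nu$.
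By invariance of domain, it is onto.
Thus $\nu\colon\Sigma\to\Un_p$ is a diffeomorphism, contrary to our assumption.

\smallskip\noindent\textit{Step 3: parallel translation.}
Consider the following flow on orthonormal pairs $(\zeta,v)$ of tangent vectors of $M$:
the vector $v$ moves by the geodesic flow, and $\zeta$ is parallel along this geodesic.
The set
\[Y=\{\,(y,v)\mid y\in Z,\ v\in df(\T_y\Sigma),\ |v|=1\,\}\]
is compact, and the map $(y,v)\mapsto(\nu(y),v)$ embeds it locally in the space of pairs.
Let us show that \textit{the trajectory of $(\nu(y),v)$ lifts to a curve in $Y$ through $(y,v)$}.

We use the theorem of Mitio Nagumo \cite{nagumo}:
if through each point of a locally closed set there is a curve in this set whose velocity at that point agrees with a given smooth vector field, then the trajectories of the field that start in the set stay in it for some time.

Let $y=c(s)$, where $c$ is a half-circle over $p$ and $0\leqslant s\leqslant\pi$.
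Let $N$ be the totally geodesic submanifold constructed at $x=c(\tfrac\pi2)$.
By \eqref{eq:N}, the geodesic $\sigma$ with $\sigma'(0)=v$ runs in $N$ for small times.
The parallel translate of $\nu(x)$ along $\sigma$ is normal to $N$; so it equals $\nu(x_\tau)$ for a short curve $x_\tau$ through $x$.

The moving lemma provides half-circles $c_\tau$ through $x_\tau$.
The arc $\nu\circ c_\tau$ starts at $\eta(\sigma(\tau))$ and passes through $\nu(x_\tau)$.
Both of these fields have zero covariant derivative at $\tau=0$; for the first one, recall that the second fundamental form of $P_{c(0)}$ vanishes at $p$.
Hence the same holds for the smooth field $\tau\mapsto\nu(c_\tau(s))$.
Applying \eqref{eq:N} to $c_\tau$, we get $(c_\tau(s),\sigma'(\tau))\in Y$.
This curve has the velocity required in Nagumo's theorem.

So trajectories lift locally.
The lifts are unique and uniformly Lipschitz, and $Y$ is compact; hence they extend for all times.

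\smallskip\noindent\textit{Step 4: $Z\subset\bar Z^\circ$.}
By Steps 2 and 3, through each point of $Z$ there is a smooth curve $y\colon\RR\to\Sigma$ such that $f\circ y$ is a unit-speed geodesic and $\nu\circ y$ is parallel.
By part (c) of the front lemma, $y$ is a unit-speed curve in a fiber $\bar F$ of the opposite front.
By part (b), the map $f\colon\bar F\to M$ is $1$-Lipschitz.
Since $f\circ y$ is a unit-speed geodesic, the curve $y$ is locally shortest in $\bar F$.
Thus $\bar\nu\circ y$ runs along a great circle, and all points of $y$ belong to $\bar Z^\circ$.

\smallskip

By symmetry, $Z\subset\bar Z^\circ\subset\bar Z\subset Z^\circ\subset Z$.
So all four sets coincide, and they are open, closed, and nonempty.
Hence $Z^\circ=\bar Z^\circ=\Sigma$, and the statement follows from Steps 1 and 2.
\end{proof}

\paragraph{Proof of the rigidity theorem.}\label{end}
By §~\ref{without}, there is a half-circle in $\Sigma$; so the conclusion of §~\ref{with} holds.
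This conclusion is local, and the fundamental group of $M$ is finite.
Passing to finite covers, we can assume that $M$ is simply connected.

Let $N$ be the image of the map $x\mapsto df(\T_x\Sigma)$ in the Grassmann bundle of $M$.
A germ of a totally geodesic submanifold is determined by its tangent space, and $\Sigma$ is compact.
Therefore $N$ is a closed connected manifold of positive dimension, and its projection to $M$ is a totally geodesic immersion.
The front defines a local diffeomorphism $\Sigma\to\Un^\perp N$, which is a finite covering.
The opposite front gives a manifold $\bar N$ of positive dimension and a covering $\Sigma\to\Un^\perp\bar N$.

Two points of $\Sigma$ have the same image in $\Un^\perp N$ if and only if $\nu$ maps their neighborhoods to the same germ of a submanifold of $\Un M$.
This condition is preserved by the geodesic flow.
So we can identify $\Un^\perp N$ with $\Un^\perp\bar N$ and glue the normal $\tfrac\pi4$-disc bundles of $N$ and $\bar N$ into a closed manifold.
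The two normal exponential maps define a local diffeomorphism from this manifold to $M$.
Since $M$ is simply connected, it is a diffeomorphism.

In particular, $N$ is embedded, and $f_t$ covers the tube of radius $t$ around $N$ for $0<t<\tfrac\pi2$.
By the Guijarro--Wilhelm theorem, $M$ is a sphere or a projective space with a standard metric.
By \eqref{eq:split} and part (c) of the front lemma,
\begin{equation}\label{eq:sec}
\sec(v,\zeta)=1\qquad\text{for all unit vectors}\quad v\in\T_pN\quad\text{and}\quad\zeta\perp\T_pN.
\end{equation}
So the least sectional curvature of $M$ equals $1$.

If $M$ is a sphere, then it is the unit sphere, and $N$ is a great sphere of dimension between $1$ and $n-1$, as required.

Suppose that $M$ is a complex, quaternionic, or octonionic projective space.
Then \eqref{eq:sec} means that $\zeta$ is orthogonal to the projective line tangent to $v$.
So $N$ contains every projective line that is tangent to one of its tangent vectors, and the normal spaces of $N$ have the analogous property.
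In the complex and quaternionic cases, it follows that $N=\FP^k$ in $\FP^m$ and $\bar N=\FP^{m-1-k}$.
Both have positive dimension, so $1\leqslant k\leqslant m-2$.
In the octonionic plane, the tangent and normal spaces of $N$ would have dimension at least $8$.
Then $N$ would be a projective line, and $\bar N$ a point, which is excluded.
\qed

\paragraph{Final remarks.}
The completeness of $M$ cannot be dropped from either theorem.
Indeed, let $\Sigma$ be any closed manifold with sectional curvature at least $1$.
Its spherical suspension without the poles has the same curvature bound, and the normal geodesics of the equator run for time $\tfrac\pi2$ in both directions without focal points.

Gromov also proposed a pointwise variant of his conjecture.
Denote by $r_\pm(x)$ the distances to the first focal points along the normal geodesic at $x$; so $r_\pm=\min_xr_\pm(x)$.

\begin{thm}{Question}
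Suppose that $n\geqslant3$.
Does the rigidity theorem hold if we only assume that $r_+(x)+r_-(x)\geqslant\tfrac\pi2$ for all $x\in\Sigma$?
\end{thm}

If $M$ is the unit sphere, then the answer is \textit{yes} \cite[Theorem D]{duan-tian}; the same paper shows that flat Hopf tori give counterexamples for $n=2$.
Our argument does not cover this variant, since it needs one focal-free interval for all normal geodesics.

\begin{thebibliography}{99}

\bibitem{cheeger-ebin}
J. Cheeger and D. Ebin.
\textit{Comparison theorems in Riemannian geometry}.
North-Holland, 1975.

\bibitem{cheeger-gromoll}
J. Cheeger and D. Gromoll.
On the structure of complete manifolds of nonnegative curvature.
\textit{Ann. of Math. (2)} 96 (1972), 413--443.

\bibitem{chow-wan}
T.-K. A. Chow and J. Wan.
\textit{Sharp focal radius estimate and rigidity of hypersurfaces in manifolds with positive curvature}.
2026. arXiv:2606.02829.

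\bibitem{duan-tian}
L. Duan and R. Tian.
\textit{Sharp normal curvature bounds for codimension-two immersions in a ball}.
2026. arXiv:2612.46092.

\bibitem{eschenburg}
J.-H. Eschenburg.
Local convexity and nonnegative curvature --- Gromov's proof of the sphere theorem.
\textit{Invent. Math.} 84 (1986), 507--522.

\bibitem{ge}
J. Ge.
\textit{Gehring link problem, focal radius and over-torical width}.
2021. arXiv:2102.05901.

\bibitem{greene-wu}
R. E. Greene and H. Wu.
$C^\infty$ convex functions and manifolds of positive curvature.
\textit{Acta Math.} 137 (1976), 209--245.

\bibitem{gromoll-grove}
D. Gromoll and K. Grove.
A generalization of Berger's rigidity theorem for positively curved manifolds.
\textit{Ann. Sci. \'Ecole Norm. Sup. (4)} 20 (1987), 227--239.

\bibitem{gromov}
M. Gromov.
\textit{Lectures on immersions with controlled curvatures}.
2025. arXiv:2511.01796.

\bibitem{guijarro-wilhelm}
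L. Guijarro and F. Wilhelm.
Focal radius, rigidity, and lower curvature bounds.
\textit{Proc. Lond. Math. Soc. (3)} 116 (2018), 1519--1552.

\bibitem{minty}
G. J. Minty.
Monotone (nonlinear) operators in Hilbert space.
\textit{Duke Math. J.} 29 (1962), 341--346.

\bibitem{nagumo}
M. Nagumo.
\"Uber die Lage der Integralkurven gew\"ohnlicher Differentialgleichungen.
\textit{Proc. Phys.-Math. Soc. Japan (3)} 24 (1942), 551--559.

\bibitem{sacksteder}
R. Sacksteder.
On hypersurfaces with no negative sectional curvatures.
\textit{Amer. J. Math.} 82 (1960), 609--630.

\bibitem{zhu}
J. Zhu.
Width estimate and doubly warped product.
\textit{Trans. Amer. Math. Soc.} 374 (2021), 1497--1511.

\bibitem{zuhlke}
P. Z\"uhlke.
\textit{Homotopical and topological rigidity of hypersurfaces of spherical space forms}.
Preprint, 2018.

\end{thebibliography}

\end{document}
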